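\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\tr}{{\rm tr}}

\title[Primitive automorphisms of uniruled threefolds]{Primitive automorphisms of positive entropy of uniruled threefolds are Kummer examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Oguiso and Truong found a rational threefold with primitive automorphisms of positive entropy by resolving a finite quotient of an abelian threefold. We prove that there is no other way to obtain one. Every primitive automorphism of positive entropy of a smooth projective uniruled threefold is birationally conjugate to an automorphism of a finite quotient of an abelian threefold, induced by an affine map. No assumption is made on the dynamical degrees or on the anticanonical class. The main steps are the construction of an invariant Pfaff equation by means of Higgs bundles, and a sharp positivity statement for its conormal bundle, proved by reduction modulo $p$.
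\end{abstract}

\section{Introduction}

Varieties are complex and projective, except in Subsection \ref{ModP}, where we reduce modulo primes. The aim of this paper is Theorem \ref{main}. We begin with the problem behind it.

\subsection{General Problem.}
An automorphism $f$ of a manifold $X$ is {\it imprimitive} if it preserves a dominant rational map $X\dashrightarrow B$ with $0<\dim B<\dim X$, and {\it primitive} otherwise \cite{Zh09}. By the theorems of Gromov and Yomdin, it has {\it positive entropy} exactly when its first dynamical degree $\lambda_1(f)$ is larger than $1$.

Oguiso and Truong \cite[Problem 1.1]{OT} asked for many rational manifolds and Calabi-Yau manifolds with primitive automorphisms of positive entropy, and they gave the first ones in dimension $3$. These are {\it Kummer examples} in the following sense: there are an abelian variety $\mathcal A$, a finite group $G$ of automorphisms of the variety $\mathcal A$, an automorphism $F$ of $\mathcal A$ normalizing $G$, and a birational map $X\dashrightarrow\mathcal A/G$ which conjugates $f$ to the map induced by $F$.

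Among rational surfaces, Kummer examples are exceptional. Blow-ups of the plane provide a large supply of other automorphisms of positive entropy (\cite{BK}, \cite{Mc}). The problem of Oguiso and Truong therefore leads to the following question.

\begin{question}\label{Q}
Does a smooth rational threefold ever carry a primitive automorphism of positive entropy which is not a Kummer example?
\end{question}

\subsection{Earlier work.}
Zhang \cite{Zh09} showed that a threefold with such an automorphism is rationally connected or has Kodaira dimension zero. In \cite{Zh16} he obtained torus quotients from actions of ${\mathbf Z}^{n-1}$ on $n$-folds, with an additional hypothesis in the rationally connected case. Lo Bianco \cite{LB} described the possible actions on the cohomology of a threefold.

The closest result is due to Lesieutre \cite{Le}. He proved that successive smooth blow-ups of ${\mathbf P}^3$ never carry a primitive automorphism of positive entropy, and that in general the first step of the minimal model program is equivariant for an iterate. His argument cannot be continued on the resulting singular threefold, because a flipping curve may have an infinite orbit. As he observed, this already happens in the example of \cite{OT}.

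\subsection{Main Result.}
We answer Question \ref{Q} in the negative.

\begin{theorem}\label{main}
Let $X$ be a smooth projective uniruled threefold, for instance a rational one. If $f$ is a primitive automorphism of $X$ of positive entropy, then $(X,f)$ is a Kummer example.
\end{theorem}

In particular $\lambda_1(f)$ is an eigenvalue on the N\'eron-Severi group of an abelian threefold, so its algebraic degree is at most $9$. On rational surfaces this degree is unbounded.

The proof does not use an equivariant minimal model program. Let $\theta_+$ and $\theta_-$ be leading nef eigenclasses of $f$ and $f^{-1}$, and put $\zeta=\theta_+\theta_-$. If $\lambda_1(f)\neq\lambda_2(f)$, or if $K_X\zeta=0$ and the ray of $\zeta$ is irrational, we find a nef and big class on which the Chern classes vanish, and this leads to a torus. The idea of killing $c_2$ by eigenclasses is taken from \cite{Zh16}, and our use of the Hodge index theorem follows \cite{DS04}. The other cases with $K_X\zeta\le0$ are excluded by Mori theory.

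The hard case is $K_X\zeta>0$. It occurs for imprimitive maps, such as the product of a surface automorphism with the identity of a curve of genus $2$. We must recover a fibration although $X$ has no pluricanonical forms. We first show that $f$ preserves a line subsheaf of $\Omega^1_X$ of positive $\zeta$-degree. A priori it could define a singular contact structure. We then prove that its class is nef, up to exceptional divisors. For this we use the inverse Cartier transform of the associated Higgs bundle of rank $2$. Log abundance finally produces the fibration.

Section 2 contains numerical preliminaries, and Section 3 a criterion for Kummer examples. Section 4 treats all cases except $K_X\zeta>0$, which is excluded in Sections 5 and 6.

\section{Nef eigenclasses and null surfaces}

From now on $X$ and $f$ are as in Theorem \ref{main}, $K=K_X$, and $A$ is an ample class. The maximal rationally connected fibration is invariant, so $X$ is rationally connected. Hence $X$ is simply connected and ${\rm Pic}(X)$ is a lattice in $N^1(X)=N^1(X)_{\mathbf R}$.

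Curves and surfaces are irreducible. A product of two divisor classes is an element of $N_1(X)$. We use the same letter for a class and its pull-backs. The letter $C$ in an inequality denotes a constant.

\subsection{Standard tools}
We shall use the following facts repeatedly.

\medskip
(H) For $L$ nef, the form $(x,y)\mapsto Lxy$ has at most one positive eigenvalue. So if $LP^2>0$ and $LPx=0$, then $Lx^2\le0$, with equality only if $Lx=0$.

(S) For nef classes $P,Q$ on an $n$-fold, ${\rm vol}(P-Q)\ge P^n-nP^{n-1}Q$ (Siu; see \cite[Section 2.2]{Laz}).

(M) Let $P,P_1,P_2$ be nef classes on a normal ${\mathbf Q}$-factorial threefold, with $PP_1P_2=0$ and $KP_1P_2<0$. Then a very general point lies on a curve $\gamma$ with $P\gamma=0$.

Indeed, the theorem of Miyaoka and Mori \cite{MM}, applied to complete intersections approximating $(P_1+\varepsilon A)(P_2+\varepsilon A)$, gives curves with $(P+\varepsilon A)\gamma\le C\varepsilon$. They belong to finitely many classes, and we let $\varepsilon\to0$.

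(F) If $\cF\subsetneq T_X$ is an $f$-invariant foliation, then $-c_1(\cF)$ is pseudo-effective.

Otherwise $\cF$ contains a non-zero algebraically integrable foliation, by \cite{BDPP} and \cite{CP}. The largest such foliation is invariant, contrary to primitivity.
\medskip

Slopes and Harder-Narasimhan filtrations with respect to movable curve classes are those of \cite{GKP}.

\subsection{Null surfaces and neutral curves}
Put $\lambda=\lambda_1(f)>1$ and $\mu=\lambda_2(f)=\lambda_1(f^{-1})>1$. By the Perron-Frobenius theorem there are non-zero nef classes with
$$f^*\theta_+=\lambda\theta_+\,,\qquad f^*\theta_-=\mu^{-1}\theta_-\,.$$
Set $\theta=\theta_++\theta_-$ and $\zeta=\theta_+\theta_-$. The class $\zeta$ is movable, it is non-zero by (H), and $f^*\zeta=(\lambda/\mu)\zeta$.

We call a surface $V$ {\it null} if $\zeta V=0$, and a curve $\Gamma$ {\it neutral} if $\theta\Gamma=0$. Let $\cE\subset N^1(X)$ be the span of the null surfaces.

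\begin{lemma}\label{Finite}
The classes of the null surfaces are linearly independent. In particular, these surfaces are finite in number and periodic.
\end{lemma}

\begin{proof}
The rational functions whose polar divisor has $\zeta$-degree zero form an $f$-invariant subfield of ${\mathbf C}(X)$. Its transcendence degree is not $3$, since $\zeta$ is positive on big classes. By primitivity this field is ${\mathbf C}$. A linear relation between null surfaces would give a non-constant element of it.
\end{proof}

\begin{remark}\label{Eigen}
Let $V$ be a periodic surface. On an equivariant resolution of $V$, let $\eta\ne0$ be a nef eigenclass of an iterate of $f$, with eigenvalue different from $1$. Its image $\gamma\in N_1(X)$ is non-zero, and $V\gamma=0$ because $V$ is periodic. So $\gamma$ is non-negative on all surfaces.
\end{remark}

\begin{lemma}\label{Basic}
Assume that $\theta^3=0$.

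(1) We have $\theta_\pm^2=0$ and $\theta^2=2\zeta$. If $\zeta x>0$, then $x+M\theta$ is big for $M\gg0$. A curve class $\gamma$ with $\theta\gamma=0$ which is non-negative on all surfaces lies in ${\mathbf R}_{\ge0}\zeta$. The same holds on every modification of $X$.

(2) On a null surface, $\theta$ is numerically trivial and the iterates of $f$ have zero entropy. The form $\Xi\mapsto A\Xi^2$ is negative definite on $\cE$.

(3) A non-null surface contains finitely many neutral curves. Only countably many neutral curves are not contained in a null surface.

(4) If $\zeta x>0$ and $x$ is non-negative on all neutral curves, then $x+M\theta$ is nef for $M\gg0$.
\end{lemma}

\begin{proof}
(1) The form $\theta_+xy$ vanishes on the span of $\theta_\pm$. By (H), $\theta_+^2$ and $\zeta$ are linearly dependent. Their eigenvalues differ, so $\theta_+^2=0$. Likewise $\theta_-^2=0$. Write $x=P-Q$ with $P,Q$ ample. Then (S) gives ${\rm vol}(x+M\theta)\ge6M^2\zeta x-O(M)$. A class $\gamma$ as in the statement is therefore non-negative on the half-space $\{\zeta x>0\}$.

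(2) Let $V$ be null. If $\theta_+|_V\ne0$, then Remark \ref{Eigen} and (1) show that $\theta_+V$ is a positive multiple of $\zeta$. This is impossible, as the eigenvalues differ. The same applies to $\theta_-$. If the entropy on $V$ were positive, we would obtain in the same way two multiples of $\zeta$ with different eigenvalues. The last assertion follows from (H), since $\theta\Xi=0$.

(3) The nef class $\theta$ is big on a non-null surface. So a surface swept out by neutral curves is null.

(4) Represent $x+M_0\theta$ by an effective ${\mathbf R}$-divisor. For $M_1\gg M_0$, the class $x+M_1\theta$ is big on its non-null components. It is thus negative on finitely many curves only, none of which is neutral.
\end{proof}

Let $I\subset N^1(X)$ be the sum of the generalized eigenspaces of $f^*$ belonging to roots of unity. It is a rational subspace containing $K$ and $\cE$.

\begin{lemma}\label{Equal}
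Assume that $\lambda=\mu$. Then $\theta^3=0$, and there are movable classes $\gamma_\pm\neq0$ with $f^*\gamma_\pm=\lambda^{\pm1}\gamma_\pm$ such that $x\theta_\pm=(\zeta x)\gamma_\pm$ for all $x\in I$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1]{Tr}, applied to $f^{\pm1}$, the numbers $\lambda^{\pm1}$ are simple eigenvalues on $N^1(X)$, and all other eigenvalues have modulus in $[\lambda^{-1/2},\lambda^{1/2}]$. By duality the same holds on $N_1(X)$. Hence $\theta_\pm^2=0$. Let $\gamma_\pm$ be the Perron-Frobenius eigenvectors in the movable cone, normalized by $\gamma_\pm\theta_\mp=1$. Then $x\theta_\pm$ is a multiple of $\gamma_\pm$, and pairing with $\theta_\mp$ gives the coefficient.
\end{proof}

\begin{lemma}\label{Mult}
Assume that $\theta^3=0$. Let $\widetilde X\to X$ be a smooth modification, and let $F\subset\widetilde X$ be a surface which maps onto a non-neutral curve. Let $P\in N^1(\widetilde X)$ satisfy $P\theta=y\theta$ for some $y$ in the span of $\theta_\pm$. Then $P-\eta F$ is not pseudo-effective for any $\eta>0$.
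\end{lemma}

\begin{proof}
Otherwise the divisorial Zariski decomposition \cite{Na} gives $P=P'+R$, where $P'$ is in the closed movable cone and $R\ge\eta F$. Since $\zeta P=0$, every component of $R$ is exceptional over $X$ or comes from a null surface. The latter components are killed by $\theta$. The exceptional divisors over a curve have a negative definite intersection matrix on a transversal surface. So $\theta R^2<0$. As $y\theta$ is a multiple of $\zeta$, we get $\theta P'^2=\theta R^2<0$. This is impossible for a movable class.
\end{proof}

\section{A criterion for Kummer examples}

The {\it null locus} of a nef and big class $L$ is the union of the subvarieties on which $L$ is not big. It coincides with the augmented base locus of $L$ \cite{ELMNP2}. We use the following result of Jinnouchi \cite[Theorems A and B]{Ji}. An $L^2$-stable reflexive sheaf satisfies Bogomolov's inequality with respect to $L$. If equality holds for a vector bundle, then its Hermitian-Yang-Mills metric, which is defined outside the null locus, is projectively flat there.

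\begin{proposition}\label{Criterion}
Suppose that $L\in N^1(X)$ is nef and big, and that:

(a) the null locus $Z$ of $L$ is the union of all neutral curves, and $L$ is numerically trivial on $Z$;

(b) $KL=0$ and $c_2(X)L\le0$;

(c) $c_1(\cF)L\theta_+\le0$ for every subsheaf $\cF\subset T_X$.

\noindent Then $(X,f)$ is a Kummer example.
\end{proposition}

\begin{proof}
{\it Step 1. The null locus.} The set $Z$ is invariant, and its surfaces are null. Let $U=X\setminus Z$. On a modification of $X$ which is an isomorphism over $U$, we can write $L$ as the sum of an ample class and an effective divisor $R$ lying over $Z$. Then $-R$ is ample on the preimage of $Z$. By Grauert's criterion, $U$ is the complement of a finite set in a normal compact Moishezon space $X'$. Moreover $f|_Z$ has zero entropy, by Remark \ref{Eigen} and the bigness of $L$.

We claim that a class $x$ with $xL=0$ is a combination of surfaces of $Z$. Write $L=A'+\Delta$ with $A'$ ample and $\Delta$ effective. By (H), after subtracting such a combination we may assume that $xA'V=0$ for all surfaces $V\subset Z$. The Hodge index theorem on $V$ then gives $x^2V\le0$ for every surface $V$: we use $A'$ if $V\subset Z$, and $L$ otherwise. Hence $0=x^2L\le x^2A'$, and $x=0$ by (H).

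\smallskip
{\it Step 2. $T_X$ is $L^2$-semistable.} Consider a filtration of $T_X$ whose quotients are $L^2$-semistable, with ranks $r_i$ and first Chern classes $g_i$. By (b) and Bogomolov's inequality,
\begin{equation}\label{Bog}
\sum_i g_i^2L/r_i\ \ge\ (K^2-2c_2(X))L\ \ge\ 0\,.
\end{equation}
Suppose that $T_X$ is unstable, and take the Harder-Narasimhan filtration. As in Bogomolov's instability theorem \cite[Section 7.3]{HL}, (\ref{Bog}) and (H) imply that one of its members has first Chern class $g$ with $gL^2>0$ and $g^2L\ge0$.

Both $g$ and $\theta_+$ lie in the closed positive cone of the form $Lxy$. So (c) forces $(g-t\theta_+)L=0$ for some $t>0$. By Step 1, $(f^n)^*g-t\lambda^n\theta_+$ is bounded. This is absurd, because $CA-c_1(\cF)$ is pseudo-effective for all $\cF\subset T_X$, with one constant $C$.

\smallskip
{\it Step 3. $T_X$ is not $L^2$-stable.} Otherwise equality holds in Bogomolov's inequality, and $T_U$ has a projectively flat Hermitian metric $h$. Let $h'$ be the metric conformal to $f^*h$ with $\det h'=\det h$, and put $s=h^{-1}h'$. The function $\tr\,s$ is the squared norm of the identity, a holomorphic section of the flat bundle ${\rm Hom}((T_U,h),(T_U,h'))$. So it is plurisubharmonic. It extends to $X'$ and is therefore constant.

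It follows that $s$ is parallel. Hence $s$ is holomorphic on $U$ and meromorphic on $X$. By stability it is scalar, so $f$ is conformal for $h$. Then the Lyapunov exponents of an ergodic measure carried by $U$ are all equal. However, there is an ergodic measure of positive entropy. It is carried by $U$, and it has exponents of both signs by Ruelle's inequality. This is a contradiction.

\smallskip
{\it Step 4. The torus.} Apply (\ref{Bog}) and (H) to a Jordan-H\"older filtration. We get $g_iL=0$ for all $i$. By Step 1, $T_X$ has a subsheaf or a quotient of rank one whose determinant is torsion on $U$. The bundle $K_U$ is torsion too.

The group $H_1(U,{\mathbf Z})$ is finite, by Lemma \ref{Finite} and the simple connectedness of $X$. Let $\widehat U\to U$ be the maximal abelian \'etale cover, with group $G$. The map $f$ lifts to $\widehat U$, and the lift normalizes $G$. The normalization $\widehat X$ of $X'$ in $\widehat U$ differs from $\widehat U$ by finitely many points. So the holomorphic functions on $\widehat U$ are constant. Also $K_{\widehat U}$ is trivial, and $\widehat U$ carries a non-zero vector field or a non-zero $1$-form. A fibration of $\widehat X$ which is invariant under $G$ and the lift of $f$ descends to $X$, so it must be trivial.

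Suppose that there is a vector field. It extends to $\widehat X$, so the algebraic group ${\rm Aut}^0(\widehat X)$ is non-trivial. Its rational quotient is an invariant fibration, so it has an open orbit. Thus some three vector fields have a non-zero wedge product, which cannot vanish anywhere on $\widehat U$. Then $T_{\widehat U}$ is trivial.

So there is a non-zero $1$-form in both cases. Since $\widehat X$ is a threefold with isolated singularities, this form extends to a projective resolution \cite{SS}. The Albanese map of the resolution is non-constant and invariant, hence generically finite onto its image. As $K_{\widehat U}$ is trivial, the Kodaira dimension is zero. By \cite{Ka81}, the Albanese map is birational onto an abelian threefold $\mathcal A$. Therefore $X$ is birational to $\mathcal A/G$, compatibly with $f$.
\end{proof}

\section{The cases $\lambda_1\ne\lambda_2$ and $K\zeta\le0$}

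\begin{proposition}\label{Hyperbolic}
If $\lambda\ne\mu$, then $(X,f)$ is a Kummer example.
\end{proposition}

\begin{proof}
Replacing $f$ by $f^{-1}$, we may assume that $\lambda>\mu$. Let $\gamma$ be a movable class with $(f^{-n})^*\gamma\to0$. For every $\cF\subset T_X$ we have $c_1(\cF)\gamma\le CA\cdot(f^{-n})^*\gamma$, and so
\begin{equation}\label{Contracted}
c_1(\cF)\gamma\le0\,.
\end{equation}

Suppose first that $\theta^3>0$, and take $L=\theta$. Comparing eigenvalues, we find that $c_2(X)\theta=0$, and that $x\theta^2=x^2\theta=0$ for every periodic class $x$. So $x\theta=0$ by (H). We apply this to $K$ and to the surfaces in the null locus of $\theta$, which is invariant. This gives (a) and (b) of Proposition \ref{Criterion}, and (\ref{Contracted}) gives (c).

Suppose now that $\theta^3=0$. We show that a neutral curve $\Gamma$ which lies in no null surface is periodic. If it is not, then Lemma \ref{Basic} (1) and (3) show that each $x$ with $\zeta x>0$ is non-negative on $f^n(\Gamma)$ for large $n$. So the rays of the curves $f^n(\Gamma)$ converge to the ray of $\zeta$. The ratio of two consecutive degrees then tends to $\mu/\lambda<1$, which is impossible for positive integers.

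Choose $x$ with $\zeta x>0$ in the generalized eigenspace of $\mu/\lambda$. It vanishes on periodic curves, and on null surfaces by Lemma \ref{Basic} (2). So it vanishes on all neutral curves. For $M\gg0$, the class $L=x+M\theta$ is nef and big and satisfies (a). Comparing eigenvalues gives $c_2(X)L=K^2L=KL^2=0$, and (b) follows from (H). Finally $(f^{-n})^*(L\theta_+)\to0$, which gives (c).
\end{proof}

{\it For the rest of the paper we assume that $\lambda=\mu$.} If $K\zeta<0$, then (M) covers $X$ by neutral curves, contrary to Lemma \ref{Basic} (3). In the rest of this section we assume that $K\zeta=0$. Then $K\theta_\pm=0$. Moreover $T_X$ is $\zeta$-semistable, by (F) applied to its maximal destabilizing subsheaf.

\begin{proposition}\label{Irrational}
If $K\zeta=0$ and the ray of $\zeta$ is irrational, then $(X,f)$ is a Kummer example.
\end{proposition}

\begin{proof}
Let $\cU$ be the rational subspace of classes vanishing on all neutral curves. We have $\cU\cap\cE=0$. We claim that every class $x$ with $x\theta=0$ is congruent modulo $\cE$ to a class $B\in\cU$ with $B^2\in{\mathbf R}\zeta$.

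Choose $B\in x+\cE$ with $BAV=0$ for all null $V$. The Hodge index theorem gives $B^2V\le0$ for every surface $V$: we use $A$ if $V$ is null, and $\theta$ otherwise. So $B^2\in{\mathbf R}\zeta$ by Lemma \ref{Basic} (1). For null $V$ we get $B^2V=0$, and hence $B|_V\equiv0$.

Now let $\Gamma$ be a neutral curve. Take a smooth modification of $X$, centered in $\Gamma$, with an exceptional divisor dominating $\Gamma$. The same argument applies there. It changes $B$ by null surfaces into a class which is trivial on all null surfaces, including the exceptional ones. That class is a pull-back from $X$, so it equals $B$ by Lemma \ref{Basic} (2). Therefore $B\Gamma=0$, and the claim is proved.

By Lemma \ref{Equal}, the rational subspace $(\cU\cap I)\oplus\cE$ of $I$ contains the irrational hyperplane $I\cap\zeta^\perp$. So it equals $I$, and the ray of $\zeta$ stays irrational on $\cU\cap I$. Since $c_2(X)$ is rational, there is $D\in\cU\cap I$ with $\zeta D>0$ and $c_2(X)D\le0$. For $x=K$ the class $B$ is rational, so $B^2=0$. Then $B=0$ by (H), that is, $K\in\cE$.

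Thus $L=D+M\theta$ satisfies (a) and (b) of Proposition \ref{Criterion} for $M\gg0$. Since $L\theta_+=M\zeta+(\zeta D)\gamma_+$, condition (c) follows from semistability and (\ref{Contracted}).
\end{proof}

\begin{proposition}\label{Rational}
If $K\zeta=0$, then the ray of $\zeta$ is irrational.
\end{proposition}

\begin{proof}
Suppose not, and rescale $\theta_\pm$ so that $\zeta$ is the class of an integral $1$-cycle.

\smallskip
{\it Case 1. $K+t\theta$ is pseudo-effective for some $t>0$.} Run the minimal model program, using only rays on which $\theta$ vanishes. All steps are birational by Lemma \ref{Basic} (3), and $\theta_\pm$ descend to nef classes. We reach a terminal threefold $X'$ on which $K'=K_{X'}$ is non-negative on neutral curves. We still have $K'\theta_\pm=0$.

Let $\mathcal R$ be the set of classes $y=a\theta_++b\theta_-$, with $a,b\ge0$, such that $P=K'+y$ is pseudo-effective. It is non-empty, and $0\notin\mathcal R$. Every such $P$ is nef. Indeed, if $P\Gamma<0$, then $\Gamma$ is not neutral and $P$ has positive asymptotic multiplicity along $\Gamma$, contrary to Lemma \ref{Mult}.

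Fix an ample class $A'$ on $X'$. If $P^2A'>0$, then (S), applied to $(P+\varepsilon A')-\eta\theta$ with $\varepsilon\to0$, shows that $P-\eta\theta$ is pseudo-effective for small $\eta>0$. Here we use $P^2\theta=0$. So on each ray of the open quadrant, the first point of $\mathcal R$ satisfies $P^2A'=0$. It lies on the hyperbola $2ab\,\zeta A'=-K'^2A'$, and it satisfies $K'PA'<0$.

By (M), each of these uncountably many points satisfies an equation $(K'+y)\gamma=0$ with $\gamma$ a non-neutral curve. Countably many lines meet a hyperbola in a countable set, a contradiction.

\smallskip
{\it Case 2. No class $K+t\theta$ is pseudo-effective.} Run the minimal model program with scaling of $\theta+\varepsilon A$. It ends with a terminal Mori fiber space $\pi:X'\to B$. Let $t$ be the last threshold, put $L=t(\theta+\varepsilon A)$, and let $L'$ be the image of $L$ on $X'$. Then $K_{X'}+L'=\pi^*M$ with $M$ nef, and $K+L-\pi^*M$ is effective on a common resolution. As $\varepsilon\to0$ we have $t\to\infty$, while $t\varepsilon$ stays bounded. For every nef class $H$ on $X'$,
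\begin{equation}\label{Degree}
2t^2\zeta H\le L^2H\le L'^2H\,.
\end{equation}

If $B$ is a point, take $H=-mK_{X'}$, where $m$ is the index. By \cite{Ka92}, $m$ and $-K_{X'}^3$ are bounded. If $B$ is a curve, take for $H$ a fiber, so that $L'^2H\le9$. In both cases $\zeta H$ is a positive integer, and (\ref{Degree}) bounds $t$.

So $B$ is a surface for small $\varepsilon$. It is rational, and has Du Val singularities \cite{MP}. Let $S$ be its minimal resolution. Pushing forward $L^2$ and $\zeta$ from a common resolution, we obtain nef classes $\Lambda$ and $z$ on $S$. The class $z$ is integral and $\Lambda-2t^2z$ is nef. By Lemma \ref{Finite}, $zb\ge1$ for every curve $b$ through a general point of $S$.

Now $-\pi_*(K_{X'}^2)$ is $4K_B$ plus the discriminant curve. So (\ref{Degree}) gives
$$\Lambda^2\le4(M-K_S)\Lambda\,.$$
Moreover $M\Lambda\le(K+L)L^2\le Ct^2$, because $K\theta=0$ and $\theta^3=0$.

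Suppose that $-K_S\Lambda\ge t^2$. By \cite{MM}, a general point lies on a curve $b$ with
$$2t^2\le\Lambda b\le 4\Lambda^2/(-K_S\Lambda)\le C\,,$$
which is false for large $t$. Hence $-K_S\Lambda<t^2$, and $4t^4z^2\le\Lambda^2\le Ct^2$. So $z^2=0$.

The pull-back of $K_S$ is a subsheaf of $\Omega^2_X$, which is $\zeta$-semistable of slope zero. Thus $K_Sz\le0$, and $z$ is effective by the Riemann-Roch theorem. Its pull-back is a non-zero nef effective divisor of $\zeta$-degree $z^2=0$. The image of this divisor in $X$ is a non-zero class $\Xi\in\cE$ with $A\Xi^2\ge0$. This contradicts Lemma \ref{Basic} (2).
\end{proof}

\section{An invariant Pfaff equation}

It remains to exclude the case $K\zeta>0$, {\it which we assume from now on}. Let $\cG\subset\Omega^1_X$ be the maximal destabilizing subsheaf for $\zeta$, possibly $\Omega^1_X$ itself. It is $f$-invariant and has positive slope.

\begin{proposition}\label{Pfaff}
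The sheaf $\cG$ has rank one.
\end{proposition}

Suppose that its rank $r$ is $2$ or $3$. After an equivariant modification, we may assume that $\cG$ is an $f$-linearized $\zeta$-semistable vector bundle, and that the map $\cG\to\Omega_X^1$ degenerates only on null surfaces and in codimension at least $2$. Put $h=c_1(\cG)/(r+1)$. We follow Simpson's proof of the Miyaoka-Yau inequality \cite{Si}, on surfaces where it is almost an equality. First we need enough sections.

\begin{lemma}\label{Sections}
There are a ${\mathbf Q}$-divisor $\ell$ with $\zeta\ell>\zeta h$, an integer $q>0$, and sections $\sigma_j$ of $\Sym^q\cG\otimes\cO(-q\ell)$ with the following property. Their common zeros on ${\mathbf P}(\cG)$ lie over a finite union $Z_0$ of null surfaces and curves.
\end{lemma}

\begin{proof}
Let $\pi:Y={\mathbf P}(\cG)\to X$ and $\xi=c_1(\cO_Y(1))-c_1(\cG)/r$. Fix a small $\varepsilon>0$, and put $L=\varepsilon A+M\theta$ and $\Lambda=\xi+L$. We perturb $L$ slightly to make it rational. Apply (S) to $\Lambda=(\xi+CA+L)-CA$. If $R$ is the rank of $\Sym^q\cG$, we obtain for large and divisible $q$
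\begin{equation}\label{Lower}
h^0(Y,q\Lambda)\ge(1-O(1/M))\,Rq^3L^3/6\,.
\end{equation}

Let $V\subset Y$ be a subvariety dominating $X$ or a non-null surface $D$. We claim that the asymptotic multiplicity of $\Lambda$ along $V$ tends to $0$ as $M\to\infty$. Suppose that it stays larger than a small $\eta>0$.

Let $\Gamma$ be the intersection of two general members of $|lL|$, with $l\gg0$. We have $L^2=2M^2\zeta+O(M)$. So by the Mehta-Ramanathan theorem, all slopes of $\pi_*\cO(q\Lambda)|_\Gamma$ equal $(1+O(1/M))qL\Gamma$. Let $\cS$ be its subsheaf of sections vanishing to order $\eta q$ along $V\cap\pi^{-1}(\Gamma)$. There is $\eta'>0$, independent of $M$ and $q$, with the following properties.

If $V$ dominates $X$, then $\cS$ has rank at most $(1-\eta')R$. If $V$ dominates $D$, then $D\Gamma$ is comparable to $L\Gamma$. In that case $\cS$ has colength at least $\eta'RqL\Gamma$, and its slopes are positive since $\eta$ is small.

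Filter the sections of $q\Lambda$ by their orders of vanishing along the two surfaces. If $\mu_\alpha$ are the slopes of $\cS$, counted with multiplicity, then
\begin{align*}
h^0(Y,q\Lambda)&\le\sum_{i,j\ge0}h^0\big(\Gamma,\cS(-(i+j)lL)\big)
\le\sum_\alpha\frac{\max(\mu_\alpha,0)^3}{6(lL\Gamma)^2}+o(Rq^3)\\
&\le(1-\eta'+O(1/M))\,Rq^3L^3/6\,.
\end{align*}
This contradicts (\ref{Lower}), and proves the claim.

For a given $\eta$, the closed set where $\Lambda$ has asymptotic multiplicity at least $\eta$ decreases with $M$. By the claim, it eventually lies over null surfaces and curves. By uniform global generation for multiplier ideals (\cite[Section 11.2]{Laz}, \cite{ELMNP1}), it contains the stable base locus of $\Lambda+\eta A_Y$. Here $A_Y$ is a fixed multiple of the ample class $\xi+CA$, and $1/\eta$ is an integer. The class $\Lambda+\eta A_Y$ is proportional to $c_1(\cO_Y(1))-\ell$ for some $\ell$. For small $\varepsilon$ and $\eta$, the number $\zeta\ell$ is close to $\zeta c_1(\cG)/r>\zeta h$.
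\end{proof}

We enlarge $Z_0$ so that $\cG$ is a subbundle of $\Omega^1_X$ outside $Z_0$.

\begin{proof}[Proof of Proposition \ref{Pfaff}]
Taking $A$ close to the ray of $\theta_+$, we may assume that $A$ is very ample and $(\ell-h)\theta_-A>0$. Let $\omega$ be a K\"ahler form in $A$, let $H\in|A|$ be smooth, and put $H_n=f^n(H)$. The classes $\lambda^{-n}H_n$ converge to $c_0\theta_-$ with $c_0>0$, and $H_n^2=O(\lambda^n)$. Fix a Hermitian metric on $\cG^*$. Its pull-back by $T_X\to\cG^*$ is a semipositive $(1,1)$-form $\omega_\cG$. We normalize curvature forms so that they represent Chern classes. Constants below do not depend on $n$.

\smallskip
{\it Step 1. Almost flat Higgs bundles.} Fix a small $\delta>0$. By the Aubin-Yau theorem, $H_n$ has a K\"ahler form $W$ of class $A+\delta K_{H_n}$ with ${\rm Ric}\,W=(\omega-W)/\delta$. The bisectional curvature of $\omega|_{H_n}$ is bounded above. So the Chern-Lu inequality gives $\omega\le CW$.

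On $H_n$, give $\cG\oplus\cO$ the Higgs field defined by $\phi:\cG\to\Omega^1_{H_n}$. Its slope is $hW$. For small $\delta$ and large $n$ we have $\ell W>hW>0$. A saturated Higgs subsheaf either lies in $\ker\phi\oplus\cO\subset\cO(-H_n)\oplus\cO$, or contains $\cO$. In the first case its slope is at most $0$. In the second case its quotient is a quotient of $\cG$, and has slope at least $\ell W$ by Lemma \ref{Sections}. So the Higgs bundle is stable.

Take its Hermitian-Yang-Mills metric \cite{Si}. The two summands are orthogonal, and their curvatures are
$$\Theta_{\cO}=\rho-k+e_{\cO}\,,\qquad\Theta_{\cG}=\rho+\Phi+e_{\cG}\,.$$
Here $\rho$ is a closed form of class $h$. The terms $k$ and $\Phi$ come from $\phi\phi^*$ and $\phi^*\phi$, so that $0\le\Phi\le k\cdot{\rm id}$ and $\tr\,\Phi=k$. The error $e=(e_\cG,e_\cO)$ is primitive. Its squared $L^2$-norm is bounded by a multiple of the discriminant of $\cG\oplus\cO$ on $H_n$. The Chern classes of $\cG$ are $f$-invariant, so
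$$\|e\|_{L^2}\le C\,,\qquad |h^2H_n|\le C\,.$$

The Bochner formula for $\phi$ gives $\Delta_W\log\tr_Wk\ge\tr_Wk-1/\delta$. Hence $k\le W/\delta$. The form $k-e_\cO$ is closed of class $h$. Squaring it, we obtain
\begin{equation}\label{RankOne}
\int_{H_n}k^2=O(\lambda^{n/2})\,,
\end{equation}
whereas the volume of $H_n$ is comparable to $\lambda^n$.

\smallskip
{\it Step 2. A limit current.} Let $\Phi$ act on $\Sym^q\cG$ as a derivation, and define
$$k'=\sum_j\langle\Phi\sigma_j,\sigma_j\rangle\Big/\Big(q\sum_j|\sigma_j|^2\Big)\,,\qquad 0\le k'\le k\,.$$
With a fixed smooth metric on $\ell$, we have
$$q^{-1}dd^c\log\sum_j|\sigma_j|^2\ge c_1(\ell)-\rho-k'-C|e|W\,.$$
Pass to a subsequence so that $\lambda^{-n}k\wedge[H_n]$ and $\lambda^{-n}k'\wedge[H_n]$ converge to positive currents $S\ge S'$ on $X$. The last inequality shows that, for every K\"ahler form $\beta$ on $X$,
\begin{equation}\label{Mass}
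\langle S',\beta\rangle\ge c_0(\ell-h)\theta_-[\beta]\,.
\end{equation}
In particular $S'\ne0$.

The current $S$ is closed of class $c_0h\theta_-$. Its restriction to a subvariety is closed, and the pull-backs of this restriction by $f^m$ have mass $O(\lambda^{-m})$. This is impossible for a non-zero current carried by a curve. By Lemma \ref{Basic} (2), it is also impossible for one carried by a null surface. So $S$ has no mass on $Z_0$.

The form $k$ is the pull-back of the metric induced on $\cG^*={\rm Hom}(\cG,\cO)$. Let $\kappa$ be the least eigenvalue of that metric with respect to the fixed one, so that $k\ge\kappa\omega_\cG$. On a compact subset of $X\setminus Z_0$, compute $k'$ with the dual metric on $\cG$. The denominator is at least $C^{-1}\kappa^{-q}$, because the $\sigma_j$ have no common zero. The numerator is at most $C\kappa^{1-q}\omega_\cG$. So $k'\le C\kappa\omega_\cG$ there. By (\ref{RankOne}) and the Cauchy-Schwarz inequality,
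\begin{equation}\label{Directed}
S'\wedge\omega_\cG=0\,.
\end{equation}
If $r=3$, then $\omega_\cG$ is positive outside $Z_0$, and we have a contradiction.

\smallskip
{\it Step 3. The case $r=2$.} Now $\cG$ defines a foliation by curves, and $S'$ is tangent to it. Each class $\theta_\pm$ contains a unique closed positive current $T_\pm$, which has continuous potentials \cite{DS10}. These currents are extremal, because a class between $0$ and $\theta_\pm$ is contracted at the extreme rate by $f^{\mp1}$.

Assume first that $T_-\wedge\omega_\cG^2\ne0$. Put $\tau=\omega_\cG^2/\omega^2$ on $H_n$. It depends only on the tangent plane. The Gauss lifts of $H_n$ to the bundle of tangent planes of $X$ have volume $O(\lambda^n)$. Normalize them by $\lambda^{-n}$ and take a limit. Its restriction to the analytic set $\{\tau=0\}$ is closed, by the Skoda-El Mir theorem. It projects to a closed current dominated by $c_0T_-$ and killed by $\omega_\cG^2$. By extremality it vanishes. So for small $\tau_0$ and large $n$, the set $\{\tau<\tau_0\}$ is an arbitrarily small proportion of $H_n$.

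Let $\exp(w)$ be the trace of the induced metric on $\cG^*$ with respect to the fixed one. Then $dd^cw\ge k-C\omega-C|e|W$, and Stokes' theorem gives
$$\int_{w>R}k\wedge\omega\le C\int_{w>R}\omega^2+O(\lambda^{n/2})\,.$$
We have $\tau\exp(w)\le C\,\tr_\omega k$. So $\{w>R\}$ is a small proportion of $H_n$ when $R$ is large. On its complement $k\le C\exp(R)\omega$. It follows that $\{\tau<\tau_0\}$ carries an arbitrarily small part of the mass $\lambda^{-n}k\wedge\omega$. Elsewhere $\omega\le C\omega_\cG/\tau_0$. So (\ref{Directed}) gives $S'=0$, a contradiction.

Exchanging $f$ and $f^{-1}$, we also exclude $T_+\wedge\omega_\cG^2\neq0$. So the local potentials of $T_+$ are harmonic along the leaves. Write $T_+=\beta_0+dd^cu$ with $\beta_0$ smooth. Since $u$ is continuous and $S$ has no mass on $Z_0$, neither has the measure $S\wedge T_+$. Choose a compact set $Q\subset X\setminus Z_0$ whose interior carries almost all of it.

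Apply Richberg's regularization to $u$, using flow boxes for the charts which meet $Q$. Thus $u_\varepsilon$ is a regularized maximum, with parameter comparable to $\varepsilon$, of local convolutions of $u$ plus $\varepsilon$ times fixed cut-off functions. The first and second derivatives of $u$ along the leaves are continuous, so convolution approximates them uniformly. We obtain K\"ahler forms $\beta=\beta_0+C\varepsilon\omega+dd^cu_\varepsilon$, with $u_\varepsilon\to u$ uniformly, whose restrictions to the leaves are $O(\varepsilon)$ on $Q$.

Then $S'\wedge\beta$ has mass $O(\varepsilon)$ on $Q$. Outside $Q$ it is dominated by $S\wedge\beta$, which converges to $S\wedge T_+$. So $\langle S',\beta\rangle$ can be made arbitrarily small. This contradicts (\ref{Mass}), whose right side tends to $c_0(\ell-h)\zeta>0$.
\end{proof}

\section{Positivity of the conormal bundle}

By Proposition \ref{Pfaff}, $f$ preserves a Pfaff equation $\alpha=0$. It has no rational first integral, since $f$ is primitive. So it has finitely many integral surfaces \cite{Jo}. After an equivariant modification, these surfaces and the null surfaces form an invariant simple normal crossing divisor $E$. Let $\cN\subset\Omega^1_X(\log E)$ be the saturated line bundle defined by $\alpha$. It is invariant, and $\zeta\cN>0$.

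\subsection{Correction along the null surfaces}

\begin{lemma}\label{Correction}
There is an effective ${\mathbf Q}$-divisor $\Xi\in\cE$ such that $N=\cN-\Xi$ is non-negative on all neutral curves, and $N^2=-c\zeta$ with $c\ge0$.
\end{lemma}

\begin{proof}
Let $\Xi$ maximize the strictly concave function $(\cN-\Xi)^2A$ on the effective divisors in $\cE$. It is rational. For every null surface $V$ we have $NAV\ge0$, with equality if $V\subset{\rm Supp}\,\Xi$.

We claim that $N^2V\le0$ for every surface $V$. If $V\subset{\rm Supp}\,\Xi$, this is the Hodge index theorem. Otherwise $N|_V\le\cN|_V$. On a resolution of $V$, the bundle $\cN$ maps non-trivially to $\cO$, by the residue, or to a logarithmic cotangent bundle. By the Bogomolov-Sommese theorem, $N|_V$ is not big. Nor is $-N|_V$ big. For null $V$ this follows from $NAV\ge0$, and otherwise from $N\theta V\ge0$ (Lemma \ref{Equal}). This proves the claim.

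Since $N^2\theta=0$, Lemma \ref{Basic} (1) gives $N^2=-c\zeta$ with $c\ge0$. So $N^2V=0$ for null $V$. Hence $N|_V$ is pseudo-effective, and it is numerically trivial if $V\subset{\rm Supp}\,\Xi$. It follows that $\Xi$ is also a maximizer when $A$ is replaced by any nef class.

Let $\Gamma$ be a neutral curve. Take a log resolution $g:X_1\to X$ of $E$, centered in $\Gamma$, with an exceptional divisor dominating $\Gamma$. Add the exceptional divisors to the boundary and repeat the construction. We get $N_1$ with $N_1^2=-c_1\zeta$. The class $g^*N$ is a competitor on $X_1$, and $g_*N_1$ is one on $X$. Therefore
$$N^2A\le N_1^2\,g^*A\le(g_*N_1)^2A\le N^2A\,.$$
So $c_1=c$. Strict concavity for an ample class on $X_1$ then gives $N_1=g^*N$. Thus $g^*N$ is pseudo-effective on a surface dominating $\Gamma$, and $N\Gamma\ge0$.
\end{proof}

For $y=a\theta_++b\theta_-$ we have $(N+y)^3=(6ab-c)\zeta N$. The next statement says that this class is nef as soon as its cube allows it.

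\begin{proposition}\label{Nef}
If $a,b>0$ and $6ab\ge c$, then $N+a\theta_++b\theta_-$ is nef.
\end{proposition}

\subsection{Reduction modulo $p$}\label{ModP}

We prove Proposition \ref{Nef}. The use of a lifting modulo $p^2$ to obtain positivity goes back to \cite{DI}; see \cite{La} for Higgs bundles. The argument with resultants in Step 4 is modelled on Dyson's lemma.

We may assume that $6ab>c$. Suppose that $(N+y)\Gamma<0$ for a curve $\Gamma$. It is not neutral. Let $F$ be the divisor obtained by blowing up the generic point of $\Gamma$, on a fixed smooth modification of $X$. We shall contradict Lemma \ref{Mult}.

Take a small $\varepsilon>0$. For $D=y+\varepsilon A$ we have $D^3+DN^2=\varepsilon(6ab-c)\zeta A+O(\varepsilon^2)$. We perturb $D$ to a rational class, keeping $D-y-\frac\varepsilon2A$ ample and
\begin{equation}\label{Positive}
D^3+DN^2>0\,.
\end{equation}
All auxiliary divisor classes, surfaces and families of curves below are chosen in characteristic zero. We then spread out, and pass to a geometric fiber of large characteristic $p$. Finally $m$ is a large and divisible integer.

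\smallskip
{\it Step 1. The bundle $H$.} The pair $(X,E)$ lifts modulo $p^2$. Apply the inverse Cartier transform (\cite{OV}; see \cite[Appendix]{LSYZ} for the logarithmic case) to $\cN\oplus\cO$ with Higgs field $\alpha$. This gives an extension of $\cN^p$ by $\cO$, with a logarithmic connection whose $p$-curvature is, up to sign, the Frobenius pull-back of $\alpha$. Pulling the extension back to $N_p=p\cN-\lfloor p\Xi\rfloor$, we get
$$0\to\cO\to H\to\cO(N_p)\to0$$
with a logarithmic connection $\nabla$.

Let $w$ be the section $1$ of $\cO$, and complete it locally to a frame $(u,w)$. Then $\nabla w=0$. The $p$-curvature kills $w$ and sends $u$ to a non-zero multiple of $w$.

Let $B$ be a smooth curve transversal to $E$, with $\alpha|_B\ne0$ and $NB>0$. The only $\nabla$-invariant line subbundle of $H|_B$ is $\cO$, and it does not destabilize. So a destabilizing line subbundle has a non-zero second fundamental form. If $H|_B$ is semistable, the same holds for its first unstable Frobenius pull-back, if any, with the canonical connection. Hence all slopes of $\Sym^nH|_B$ are equal to
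\begin{equation}\label{Slopes}
nN_pB/2+O(n)\,,
\end{equation}
where the constant depends only on the genus of $B$ and on $EB$.

\smallskip
{\it Step 2. A section.} For a ${\mathbf Q}$-divisor $D'$, set
$$\cS(D')=\Sym^{2m}H\otimes\cO(mpD'-mN_p)\,.$$
This bundle is filtered by the line bundles $mpD'+jN_p$ with $|j|\le m$. So
\begin{equation}\label{RR}
\chi(X,\cS(D))=m^4p^3\big((D^3+DN^2)/3+o(1)\big)\,.
\end{equation}
We bound $h^2$ by restricting to surfaces.

By Lemmas \ref{Correction} and \ref{Basic} (4), some class $N+M_1\theta$ is nef. Let $S_0$ be a very general, very ample surface whose ray is close to that of $N+M_1\theta+\frac\varepsilon4A$. Its only neutral curves are its intersections with the null surfaces $V$. Since $N^2V=0$, the classes $D\pm N$ are positive on these curves. So $D\pm N+M\theta$ are ample on $S_0$ for large $M$.

Choose a rational ample class $\Sigma$ so close to $M\theta$ that $D+\Sigma\pm N$ are ample on $S_0$, that $N(D+s\Sigma)\Sigma>0$ for $0\le s\le1$, and that
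\begin{equation}\label{Small}
c\,\zeta\Sigma<D^3+DN^2\,.
\end{equation}
By Fujita's vanishing theorem, the line bundles filtering $\cS(D+\Sigma)$, twisted by any $iS_0$ with $i\ge0$, have no $H^1$ on $S_0$. Hence $H^2(X,\cS(D+\Sigma))=0$.

Let $S\in|l\Sigma|$ be a general very ample surface, and let $D'=D+s\Sigma$ with $0\le s\le 1$. Take a general very ample curve $B\subset S$ whose ray is close to that of $D'|_S$. Finitely many curves suffice for all $s$. Filtering sections by their order along $B$ and using (\ref{Slopes}), we find that $h^2(S,\cS(D'))=0$ and
$$h^0(S,\cS(D'))\le m^3p^2\big((D'B)^2/B^2+o(1)\big)\,.$$
The number $(D'B)^2/B^2$ is as close to $D'^2S$ as we wish. On the other hand,
$$\chi(S,\cS(D'))=m^3p^2\big(D'^2S+N^2S/3+o(1)\big)\,.$$
So $h^1(S,\cS(D'))\le m^3p^2(lc\,\zeta\Sigma/3+\varepsilon')$, with $\varepsilon'$ arbitrarily small.

We pass from $\cS(D)$ to $\cS(D+\Sigma)$ by $mp/l$ twists with $S$. Therefore
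$$h^2(X,\cS(D))\le m^4p^3(c\,\zeta\Sigma/3+\varepsilon')\,.$$
By (\ref{RR}) and (\ref{Small}), $\cS(D)$ has a non-zero section $\sigma$.

\smallskip
{\it Step 3. Vanishing along $\Gamma$.} There is $\eta>0$, independent of $\varepsilon$, such that $(D+tN)\Gamma\le-2\eta$ for $1-\eta\le t\le1$. Let $\mathcal Q$ be the quotient of $\cS(D)$ by the multiples of $w^{\lfloor\eta m\rfloor}$. It is filtered by line bundles of degree at most $-\eta mp$ on $\Gamma$.

Suppose that the image of $\sigma$ in $\mathcal Q$ vanishes to order exactly $i$ along $\Gamma$. Its $i$-th jet is then a non-zero section of $\Sym^i\Omega^1_X\otimes\mathcal Q$ on the normalization of $\Gamma$. The slopes of $\Sym^i\Omega_X^1$ there are at most $Ci$. So $i\ge\eta mp/C$.

Let $v$ be the monomial valuation, at the generic point of $\Gamma$, which gives weight $1$ to two local equations of $\Gamma$, weight $p$ to $w$, and weight $0$ to $u$. We have shown that
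\begin{equation}\label{Weight}
v(\sigma)\ge\eta_1mp\,,
\end{equation}
with $\eta_1>0$ independent of $\varepsilon$, $p$ and $m$.

\smallskip
{\it Step 4. Resultants.} Factor the binary form $\sigma$ as
$$\sigma=\sigma_0\,w^{n_0}\prod_{i\ge1}\sigma_i^{n_i}\,.$$
Here $\sigma_0$ defines a divisor $V$ on $X$. The $\sigma_i$ define distinct prime divisors of ${\mathbf P}(H)$, other than $\{w=0\}$, of degrees $d_i\geq 1$ over $X$. Put $n=\sum n_id_i=2m-n_0$.

Restrict $\sigma/w^{n_0}$ to a general complete intersection curve $B$ whose ray is close to that of $\zeta$. By (\ref{Slopes}), $n_0N_pB/2\le mpDB+O(m)$. Hence $n_0\le C\varepsilon m$, with $C$ independent of $\varepsilon$.

No divisor $\{\sigma_i=0\}$ is invariant under $\nabla$. Otherwise it would be tangent to all horizontal vector fields, and also to the $p$-curvature $w\partial_u$. These fields span the tangent space of ${\mathbf P}(H)$ at its generic point, which is impossible for a reduced divisor.

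Fix $A_0$ such that $T_X(-\log E)\otimes A_0$ is globally generated. For a general section $\partial$ of this bundle, $\nabla_\partial\sigma_i$ is well defined modulo $\sigma_i$, and is not divisible by $\sigma_i$. So the resultants
$$R_{ij}={\rm Res}(\sigma_i,\sigma_j)\quad(i\ne j)\,,\qquad R_{ii}={\rm Res}(\sigma_i,\nabla_\partial\sigma_i)$$
are non-zero sections of line bundles on $X$. Define the effective ${\mathbf Q}$-divisor
$$\Delta=V+\frac1{2n}\sum_{i,j}n_in_j\,{\rm div}\,R_{ij}\,.$$
The double sum has class $n^2N_p+2n(mpD-mN_p-V)+(\sum n_i^2d_i)A_0$. Since $\sum n_i^2d_i\le n^2$, we obtain
\begin{equation}\label{Class}
\Delta/(mp)\equiv D-\frac{n_0}{2m}N+O(1/p)=y+O(\varepsilon)\,.
\end{equation}

To estimate the multiplicity of $\Delta$ along $\Gamma$, restrict to a general smooth germ of curve through a general point of $\Gamma$, with parameter $t$. Let $s=t^{e}s_0$ and $s'=t^{e'}s_0'$ be binary forms of degrees $d$ and $d'$, where $t$ divides neither $s_0$ nor $s'_0$. Then $v(s_0)\le pd$. The weighted B\'ezout inequality at the point $t=w=0$ gives
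$${\rm ord}_t\,{\rm Res}(s,s')\ge ed'+e'd+v(s_0)v(s_0')/p\ge ed'+v(s_0)v(s')/p\,.$$
Since $\nabla w=0$, differentiation lowers $v$ by at most $1$. Write $\prod\sigma_i^{n_i}=t^es_0$ on the germ, and put $v_0=v(s_0)\le pn$. Summing over $i$ and $j$, we find
$${\rm mult}_\Gamma\Delta\ge{\rm mult}_\Gamma V+\frac e2+\frac{v_0(v_0-n)}{2np}\,.$$
By (\ref{Weight}), ${\rm mult}_\Gamma V+e+v_0\ge\eta_1mp-pn_0\ge\eta_1mp/2$. Therefore
\begin{equation}\label{Multiplicity}
{\rm mult}_\Gamma\Delta\ge\eta_2mp\,,
\end{equation}
where $\eta_2>0$ depends only on $\eta_1$.

\smallskip
{\it Step 5. Return to characteristic zero.} By Lemma \ref{Mult}, $y-\eta_2F$ is not pseudo-effective. By \cite{BDPP}, it is negative on a complete intersection of ample divisors on some modification. This curve class does not depend on $\varepsilon$, and it stays movable modulo large primes. For small $\varepsilon$, (\ref{Class}) shows that $\Delta/(mp)-\eta_2F$ is negative on it. But this divisor is effective by (\ref{Multiplicity}). This contradiction proves Proposition \ref{Nef}. \qed

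\subsection{Proof of Theorem \ref{main}}
By Section 4, it suffices to derive a contradiction from $K\zeta>0$.

Suppose that $c>0$. For $y$ on the hyperbola $6ab=c$, the class $P=N+y$ is nef and $P^3=0$. Comparing eigenvalues gives $KNy=0$, so
$$KP^2=(2ab-c)K\zeta<0\,.$$
By (M) and Lemma \ref{Basic} (3), there is a non-neutral curve $\gamma$ with $(N+y)\gamma=0$. Thus countably many lines cover a branch of the hyperbola, which is absurd. So $c=0$. Letting $y\to0$ in Proposition \ref{Nef}, we see that $N$ is nef. It is non-zero since $\zeta N>0$.

If $\alpha\wedge d\alpha\ne0$, then $K+E-2\cN$ is effective. If $\alpha\wedge d\alpha=0$, then $\alpha$ defines an invariant foliation, and $K+E-\cN$ is pseudo-effective by (F). In both cases $K+E-N$ is pseudo-effective. So $K+E$ is pseudo-effective, of numerical dimension at least one.

By the minimal model and abundance theorems for log canonical threefolds \cite{KMM}, its Iitaka dimension is at least one. It is not three, because an automorphism which fixes a big class has zero entropy. Since $E$ is invariant, $f$ preserves the Iitaka fibration of $K+E$, whose base is a curve or a surface. This contradicts primitivity, and completes the proof. \qed

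\begin{remark}
(1) The theorem concerns the rational half of the problem of \cite{OT}. We do not classify the automorphisms of Calabi-Yau threefolds. Uniruledness is essential in our proof of Proposition \ref{Rational}.

(2) Rational manifolds with primitive automorphisms of positive entropy exist in every even dimension \cite{Og}. We do not know whether Theorem \ref{main} extends to all odd dimensions.
\end{remark}

\begin{thebibliography}{ELMNP2}

\bibitem[BK]{BK} E. Bedford and K. Kim, Dynamics of rational surface automorphisms: linear fractional recurrences, J. Geom. Anal. 19 (2009).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. 22 (2013).

\bibitem[CP]{CP} F. Campana and M. P\u aun, Foliations with positive slopes and birational stability of orbifold cotangent bundles, Publ. Math. IH\'ES 129 (2019).

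\bibitem[DI]{DI} P. Deligne and L. Illusie, Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham, Invent. Math. 89 (1987).

\bibitem[DS04]{DS04} T.-C. Dinh and N. Sibony, Groupes commutatifs d'automorphismes d'une vari\'et\'e k\"ahl\'erienne compacte, Duke Math. J. 123 (2004).

\bibitem[DS10]{DS10} T.-C. Dinh and N. Sibony, Super-potentials for currents on compact K\"ahler manifolds and dynamics of automorphisms, J. Algebraic Geom. 19 (2010).

\bibitem[ELMNP1]{ELMNP1} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye and M. Popa, Asymptotic invariants of base loci, Ann. Inst. Fourier 56 (2006).

\bibitem[ELMNP2]{ELMNP2} L. Ein, R. Lazarsfeld, M. Musta\c t\u a, M. Nakamaye and M. Popa, Restricted volumes and base loci of linear series, Amer. J. Math. 131 (2009).

\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, Movable curves and semistable sheaves, Int. Math. Res. Not. (2016).

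\bibitem[HL]{HL} D. Huybrechts and M. Lehn, The geometry of moduli spaces of sheaves, 2nd ed., Cambridge Univ. Press, 2010.

\bibitem[Ji]{Ji} S. Jinnouchi, The Kobayashi-Hitchin correspondence for nef and big classes, preprint, arXiv:2603.10312.

\bibitem[Jo]{Jo} J.-P. Jouanolou, Hypersurfaces solutions d'une \'equation de Pfaff analytique, Math. Ann. 232 (1978).

\bibitem[Ka81]{Ka81} Y. Kawamata, Characterization of abelian varieties, Compositio Math. 43 (1981).

\bibitem[Ka92]{Ka92} Y. Kawamata, Boundedness of ${\mathbf Q}$-Fano threefolds, Contemp. Math. 131, Part 3 (1992).

\bibitem[KMM]{KMM} S. Keel, K. Matsuki and J. McKernan, Log abundance theorem for threefolds, Duke Math. J. 75 (1994); corrections, ibid. 122 (2004).

\bibitem[LSYZ]{LSYZ} G. Lan, M. Sheng, Y. Yang and K. Zuo, Uniformization of $p$-adic curves via Higgs-de Rham flows, J. Reine Angew. Math. 747 (2019).

\bibitem[La]{La} A. Langer, Bogomolov's inequality for Higgs sheaves in positive characteristic, Invent. Math. 199 (2015).

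\bibitem[Laz]{Laz} R. Lazarsfeld, Positivity in algebraic geometry I, II, Springer, 2004.

\bibitem[Le]{Le} J. Lesieutre, Some constraints on positive entropy automorphisms of smooth threefolds, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[LB]{LB} F. Lo Bianco, On the cohomological action of automorphisms of compact K\"ahler threefolds, Bull. Soc. Math. France 147 (2019).

\bibitem[Mc]{Mc} C. T. McMullen, Dynamics on blowups of the projective plane, Publ. Math. IH\'ES 105 (2007).

\bibitem[MM]{MM} Y. Miyaoka and S. Mori, A numerical criterion for uniruledness, Ann. of Math. 124 (1986).

\bibitem[MP]{MP} S. Mori and Yu. Prokhorov, On ${\mathbf Q}$-conic bundles, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem[Na]{Na} N. Nakayama, Zariski-decomposition and abundance, MSJ Memoirs 14, 2004.

\bibitem[Og]{Og} K. Oguiso, Pisot units, Salem numbers, and higher dimensional projective manifolds with primitive automorphisms of positive entropy, Int. Math. Res. Not. (2019).

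\bibitem[OT]{OT} K. Oguiso and T. T. Truong, Explicit examples of rational and Calabi-Yau threefolds with primitive automorphisms of positive entropy, J. Math. Sci. Univ. Tokyo 22 (2015).

\bibitem[OV]{OV} A. Ogus and V. Vologodsky, Nonabelian Hodge theory in characteristic $p$, Publ. Math. IH\'ES 106 (2007).

\bibitem[Si]{Si} C. T. Simpson, Constructing variations of Hodge structure using Yang-Mills theory and applications to uniformization, J. Amer. Math. Soc. 1 (1988).

\bibitem[SS]{SS} D. van Straten and J. Steenbrink, Extendability of holomorphic differential forms near isolated hypersurface singularities, Abh. Math. Sem. Univ. Hamburg 55 (1985).

\bibitem[Tr]{Tr} T. T. Truong, The simplicity of the first spectral radius of a meromorphic map, Michigan Math. J. 63 (2014); arXiv:1212.1091.

\bibitem[Zh09]{Zh09} D.-Q. Zhang, Dynamics of automorphisms on projective complex manifolds, J. Differential Geom. 82 (2009).

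\bibitem[Zh16]{Zh16} D.-Q. Zhang, $n$-dimensional projective varieties with the action of an abelian group of rank $n-1$, Trans. Amer. Math. Soc. 368 (2016).

\end{thebibliography}

\end{document}
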